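\documentclass[oneside]{amsart}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SH}{SH}

\title[New conical symplectic resolutions]{New conical symplectic resolutions from contractions of IHS manifolds of $OG10$ type}
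\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct ten-dimensional conical symplectic resolutions from birational contractions of irreducible holomorphic symplectic (IHS) manifolds of $OG10$ type. They come from the Niemeier lattice with root system $E_6^4$, and in the most symmetric one three strata of $E_6$ singularities meet at a point. We prove that one of our singularities lies outside all the standard families. It is not a product, and it occurs on no quiver variety, finite quotient, hypertoric variety, Coulomb branch, affine Grassmannian slice or Slodowy slice. The proof starts from a symplectic birational involution and uses a lattice criterion for two flopping loci to meet.
\end{abstract}
\maketitle

\section{Introduction}

Contracting curves on a $K3$ surface produces du Val singularities. In higher dimension, Namikawa and Odaka \cite{NO} proved that every singularity of a projective contraction of an irreducible holomorphic symplectic (IHS) manifold is the vertex of a conical symplectic variety. Conical symplectic varieties with a symplectic resolution are central objects in geometric representation theory, and they are hard to find. The standard sources are quiver varieties, hypertoric varieties, Slodowy slices, slices in affine Grassmannians and Coulomb branches (see \cite{Kam}), together with a few finite quotients such as that of Bellamy and Schedler \cite{BS13}. Moduli of sheaves on $K3$ surfaces lead back to this list. Their local models are quiver varieties \cite{AS}, and so is the model for O'Grady's singularity studied by Lehn and Sorger \cite{LS}.

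For manifolds of $OG10$ type, the study of finite groups forces one to work with contractions. Such manifolds have no nontrivial symplectic automorphisms of finite order \cite{GGOV}. They do have many finite groups of symplectic \emph{birational} transformations, classified by Marquand and Muller \cite{MM}, and these become regular on singular models. Marquand \cite{Mq} showed that the model for an involution of Nikulin type is obtained by contracting $120$ disjoint copies of $\bP^5$, and pointed out that the singularities of such models are not understood in general. In this paper, we show that contractions of manifolds of $OG10$ type are a source of new symplectic resolutions.

By a \textbf{du Val stratum} we mean a component of codimension two of the singular locus. Its type is that of the transverse singularity at a general point. Our main result is the following.

\begin{theorem*}[Theorem \ref{thm:main}]
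Let $R_2,R_3\in\{E_6,A_5,D_4\}$. There exist a contraction $X\to Y$ of an IHS manifold of $OG10$ type and a point $y\in Y$ lying on three du Val strata, of types $E_6$, $R_2$ and $R_3$, with the following properties. The germ $(Y,y)$ is the vertex of a conical symplectic variety with a projective symplectic resolution. It is not a product, and it is not isomorphic to the germ at any point of
\begin{enumerate}
\item a quiver variety;
\item a quotient of a symplectic vector space by a finite group;
\item a Coulomb branch, and in particular a hypertoric variety;
\item a slice in an affine Grassmannian.
\end{enumerate}
If $(R_2,R_3)=(A_5,D_4)$, then it is also not a transverse slice in the affinisation of a cover of a nilpotent orbit of a simple Lie algebra.
\end{theorem*}

The proof has three steps. We write $\Lambda:=U^3\oplus E_8^2\oplus A_2\cong H^2(X,\bZ)$.

The first step is to decide, from the lattice alone, that several exceptional loci pass through one point. By Mongardi and Onorati \cite{MO}, flopping rays are generated by classes of square $-4$ or $-8/3$ in $\Lambda^\vee$. We attach cycles to such classes $r$ and $u$, and show that their intersection is governed by the polynomial $(r.u)^3-(r.u)$. Computing the class of a Lagrangian projective space from its symmetries goes back to Hassett and Tschinkel \cite{HT}; here we use the description of the cohomology by Green, Kim, Laza and Robles \cite{GKLR}. We obtain:

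\begin{theorem*}[Theorem \ref{thm:incidence}]
Let $\pi\colon X\to Y$ be a contraction, and let $N\subseteq\Lambda$ be the lattice rationally spanned by the contracted curves. For each $r\in N$ of square $-4$, there is a five-dimensional fibre of $\pi$ which supports a nonzero multiple of $r$, and a nonzero multiple of every wall class $u\in N_\bQ$ with $u^2=-8/3$ and $|r.u|\geq2$.
\end{theorem*}

In the second step, we apply this to the involution in \cite[Table 1]{MM} whose coinvariant lattice $N_0$ has rank six. Its regular model is singular only in codimension at least six, but it has a point whose local class group has rank at least six. On a quiver variety of dimension ten, such a point would have class group of rank at most three.

In the last step, we enlarge $N_0$ by roots. As in \cite{MM}, we regard $\Lambda$ as the orthogonal complement of $E_6$ in a unimodular lattice. We write the latter as the sum of $U^3$ and the Niemeier lattice with root system $E_6^4$. Contracting roots in the three remaining copies of $E_6$ forces three du Val strata through our point. The obstruction to being a quiver variety survives, and the types of the strata exclude the other families.

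\begin{remark}
We do not classify all singularities of contractions of manifolds of $OG10$ type, and we do not have equations for our cones. The theorem concerns the families listed in it. It does not exclude descriptions by more general Hamiltonian reductions, or by partial resolutions of the exceptional quiver varieties of O'Grady type.
\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects known results on wall classes, contractions and conical symplectic varieties. In Section \ref{sec:flops} we study flopping loci and prove Theorem \ref{thm:incidence}. In Section \ref{sec:standard} we establish constraints on the singularities in the standard families. In Section \ref{sec:construction} we construct the examples and prove Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We fix notation for wall classes in Section \ref{subsec:walls} and for contractions in Section \ref{subsec:contr}. Section \ref{subsec:cones} deals with local properties of symplectic singularities. Germs are always taken in the analytic category.

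\subsection{Wall classes}\label{subsec:walls}
Root lattices are \textbf{negative definite}. Let $X$ be an IHS manifold of $OG10$ type. We identify $H^2(X,\bZ)$ with $\Lambda$ by a marking, and view classes of curves as vectors of $\Lambda^\vee$. The bilinear form is written $x.y$.

\begin{definition}
A \textbf{wall class} is a primitive vector of $\Lambda^\vee$ of square $-2$, $-2/3$, $-4$ or $-8/3$. It is \textbf{divisorial} in the first two cases and \textbf{flopping} in the last two. Vectors of square $-2$ are called \textbf{roots}.
\end{definition}

Wall classes of square $-2$ or $-4$ lie in $\Lambda$. The others are one third of the primitive vectors of $\Lambda$ of divisibility $3$ and square $-6$ or $-24$. By \cite[Theorem 3.2 and \S5]{MO}, the K\"ahler cone is a chamber for the wall classes of type $(1,1)$, and the closure of the birational K\"ahler cone is a closed chamber for the divisorial ones. Every chamber is the K\"ahler cone of a marked manifold with the same period \cite[\S5]{Mar11}. The monodromy group is $O^+(\Lambda)$ \cite{Ono}, and by Eichler's criterion it acts transitively on the wall classes of a given square.

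\subsection{Contractions}\label{subsec:contr}

\begin{definition}
A \textbf{contraction} is a birational morphism $\pi\colon X\to Y$ from a projective manifold of $OG10$ type to a normal projective variety. Its \textbf{lattice} is the primitive sublattice $N\subseteq\Lambda$ rationally spanned by the contracted curves. It is \textbf{extremal} if $N$ has rank one.
\end{definition}

The lattice $N$ is negative definite, and $\pi^*H^2(Y,\bQ)=N_\bQ^\perp$ \cite[Lemma 3.5]{BL}. Let $h$ be the pullback of an ample class. Applying Section \ref{subsec:walls} and the base point free theorem to the classes $h+\varepsilon\theta$ with $\theta\in N_\bQ$ gives the following picture.

The relative movable cone in $N_\bR$ is a chamber for the divisorial wall classes in $N_\bQ$. The flopping wall classes divide it into the relative ample cones of the projective crepant resolutions of $Y$, which are all of $OG10$ type. A rational movable class $\theta$ defines a crepant partial resolution $Y_\theta\to Y$. This is the target of a contraction whose lattice is rationally spanned by the wall classes of $N_\bQ$ orthogonal to $\theta$. The map $\pi$ is small, and $Y$ is terminal, exactly when $N_\bQ$ contains no divisorial wall class.

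\begin{lemma}\label{lem:duval}
Suppose that $N_\bQ$ contains no wall class of square $-2/3$, and that all irreducible components $R_i$ of the root system of $N$ have rank at least two. Then the du Val strata $S_i$ of $Y$ correspond bijectively to the $R_i$, and $S_i$ has type $R_i$. If $\pi^{-1}(y)$ supports a $1$-cycle whose class is not orthogonal to $R_i$, then $y\in S_i$.
\end{lemma}

\begin{proof}
The classes of the prime $\pi$-exceptional divisors are proportional to the simple roots of $N$. The reflections in those lying over one du Val stratum generate the Weyl group of its Dynkin diagram, folded by monodromy. Divisors over different strata are orthogonal \cite{Mar10}. A nontrivial folding never gives a simply laced diagram of rank at least two, which proves the first claim. A cycle as in the second claim has nonzero degree on a divisor lying over $S_i$, so it meets that divisor.
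\end{proof}

\subsection{Conical symplectic varieties}\label{subsec:cones}
An affine symplectic variety is \textbf{conical} if it has a $\bC^*$-action which contracts it to a point and for which the symplectic form is homogeneous.

\begin{theorem}\label{thm:cone}
The following hold.
\begin{enumerate}
\item \cite[Theorem 1.1]{NO} Every germ of a projective symplectic variety with a projective symplectic resolution is isomorphic to the germ at the vertex of a conical symplectic variety.
\item \cite[Appendix, Proposition A.7 and its proof]{Nam} Let $C$ be a conical symplectic variety. A projective crepant partial resolution of the germ $(C,0)$ with terminal singularities extends to an algebraic, $\bC^*$-equivariant one of $C$.
\end{enumerate}
\end{theorem}

In (2), a smooth resolution of the germ extends to a smooth resolution of $C$, since the action is contracting.

The symplectic leaves of a symplectic variety are the connected components of the strata defined by its iterated singular loci. The fibres of a crepant resolution are isotropic, and over a leaf of codimension $2k$ they have dimension at most $k$ \cite{Kal}.

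We call a germ a \textbf{product} if it is isomorphic to $A\times B$, for germs $A$ and $B$ of algebraic varieties of positive dimension.

\begin{lemma}\label{lem:product}
Suppose that $A\times B$ has canonical Gorenstein singularities. Then every projective crepant partial resolution $Y'\to A\times B$ with terminal singularities is a product $A'\times B'$ of partial resolutions of the factors.
\end{lemma}

\begin{proof}
Choose small contractible Stein representatives of $A$ and $B$. Let $A^\circ$ and $B^\circ$ be the smooth loci of terminal crepant models of these. Then $Y'$ and $A^\circ\times B^\circ$ are isomorphic in codimension one.

The terminal models are Cohen--Macaulay and smooth in codimension two, and $A$ and $B$ have rational singularities. Hence $H^1(\calO)$ vanishes on $A^\circ$, on $B^\circ$ and on their product. Units on $A^\circ$ and $B^\circ$ extend to $A$ and $B$, so they have logarithms, and therefore $H^1(A^\circ,\bZ)=H^1(B^\circ,\bZ)=0$. By the exponential sequence and the K\"unneth formula, every line bundle on $A^\circ\times B^\circ$ is an exterior product. Apply this to a relatively ample bundle on $Y'$. Its algebra of sections is then a Segre product, and $Y'$ is the relative Proj of that algebra.
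\end{proof}

\section{Incidence of flopping loci}\label{sec:flops}

In this section we prove the following.

\begin{theorem}\label{thm:incidence}
Let $\pi\colon X\to Y$ be a contraction with lattice $N$, and let $r\in N$ have square $-4$. There is a point $y\in Y$ with $\dim\pi^{-1}(y)=5$ such that $\pi^{-1}(y)$ supports $1$-cycles whose classes are nonzero multiples of
\begin{enumerate}
\item the class $r$;
\item each wall class $u\in N_\bQ$ with $u^2=-8/3$ and $|r.u|\geq2$.
\end{enumerate}
\end{theorem}

We first describe the extremal flopping contractions in Section \ref{subsec:extremal}. We compute an intersection number in Section \ref{subsec:intersection}. In Section \ref{subsec:limits} we specialise the exceptional loci to $X$ and conclude.

\subsection{Extremal contractions}\label{subsec:extremal}
Consider two extremal contractions whose rays are generated by wall classes of the same square. Some parallel transport operator sends one generator to the other. By \cite[Corollary 5.16]{BL}, it is realised by a locally trivial deformation of the contractions. In particular, their exceptional loci deform into one another (see also \cite{AV}). It is therefore enough to study one example of each type.

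\begin{proposition}\label{prop:extremal}
Let $\varphi\colon X\to\overline X$ be an extremal contraction whose ray is generated by a flopping wall class $c$.
\begin{enumerate}
\item We have $\dim\Sing\overline X\leq4$.
\item If $c^2=-4$, then $\varphi$ contracts a $\bP^5$ to a point.
\item If $c^2=-8/3$, then the exceptional locus has a component of dimension $7$ whose general fibre is $\bP^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
An example as in (2) is given in \cite[\S4.2]{MO}. For the other claims, let $S$ be a $K3$ double plane whose Picard group is generated by the two components $C,C'$ of the preimage of a tritangent line. Put $H=C+C'$. Let $t,t'$ be the Mukai vectors of $\calO_C,\calO_{C'}$, and let $w=t+t'$. Then
\[t^2=t'^2=-2,\qquad t.t'=3,\qquad w^2=2.\]
Let $Y=M_H(2w)$ be the moduli space of $H$-semistable sheaves. For a generic polarisation $H'$ near $H$, O'Grady's resolution gives a contraction $X\to M_{H'}(2w)\to Y$.

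The stable summands of a strictly polystable sheaf in $Y$ have Mukai vectors $it+jt'$ with $0\leq i,j\leq2$. These have square $-2$ or $2$, so the summands move in families of dimension $0$ or $4$. By \cite{AS}, $Y$ is locally the quiver variety of the Ext-quiver. Its leaves are thus given by the polystable types \cite{BS21}, and they have dimension $0$, $4$, $8$ or $10$.

Let $\delta$ be the class of O'Grady's exceptional divisor, whose general fibre has class $\delta/3$. Put $a=t-t'\in w^\perp\subset\Lambda$. Determinant line bundles of classes orthogonal to $t$ and $t'$ descend to $Y$. Hence the lattice $N$ of $X\to Y$ lies in $\bQ a\oplus\bQ\delta$. Now consider a point
\[p=[F\oplus\calO_C\oplus\calO_{C'}],\qquad F\text{ stable with Mukai vector }w.\]
It lies in the image of O'Grady's divisor. Moreover, its preimage in $M_{H'}(2w)$ contains a $\bP^2$ of extensions between $\calO_C$ and $\calO_{C'}$. So the curves over $p$ already span $N_\bQ=\bQ a\oplus\bQ\delta$.

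We have $a^2=-10$, $\delta^2=-6$ and $(a+\delta)/2\in\Lambda$ \cite[Theorem 1.1]{MO}. Thus $a/2+\delta/2$ and $a/2+\delta/6$ are flopping wall classes, one of each type. Both types of extremal contraction therefore occur with $\overline X=Y_\theta$ for suitable $\theta$.

Let $Z$ be a component of $\Sing\overline X$. Hamiltonian vector fields of $Y$ lift to $\overline X$ and preserve $Z$, so $Z$ maps onto the closure of a leaf. The general fibres of this map are both symplectic and isotropic, hence finite. Since $\overline X$ is terminal, $\dim Z$ is $0$ or $4$. This proves (1).

The Ext-quiver at $p$ has dimension vector $(1,1,1)$. It has two loops at $F$, and edges of multiplicities $w.t=1$, $w.t'=1$ and $t.t'=3$. Hence $(Y,p)$ is the product of $\bC^4$ and a hypertoric variety of dimension six. The resolutions of the latter have Picard group
\[\{(\theta_0,\theta_1,\theta_2)\in\bZ^3\mid\theta_0+\theta_1+\theta_2=0\}.\]
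On the walls $\theta_0=0$, $\theta_1=0$ and $\theta_2=0$, the contracted fibres are $\bP^1$, $\bP^3$ and $\bP^3$ respectively. Their lines have degree $\pm\theta_i$. As the curves over $p$ span $N_\bQ$, restriction identifies $N_\bQ$ with this Picard group over $\bQ$.

It follows that two flopping walls of $N_\bQ$ give exceptional components as in (3). The classes $\ell,\ell'$ of their lines are integral multiples of wall classes, and satisfy $\ell\pm\ell'=\pm\delta/3$. Since $\delta/3\notin\Lambda$, one of these two wall classes has square $-8/3$.
\end{proof}

\begin{corollary}\label{cor:small}
If $\pi\colon X\to Y$ is a small contraction, then $\dim\Sing Y\leq4$.
\end{corollary}

\begin{proof}
Let $\theta\in N_\bQ$ be $\pi$-ample. The movable cone is all of $N_\bR$, so a general path from $\theta$ to $-\theta$ gives a sequence of extremal flops over $Y$. Over any singular point of $Y$ one of these flops is nontrivial. Otherwise $\theta$ and $-\theta$ would be ample on the same fibre of positive dimension. The claim now follows from Proposition \ref{prop:extremal}(1).
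\end{proof}

\subsection{An intersection number}\label{subsec:intersection}
In this subsection, powers denote cup products and we write $q(\alpha)=\alpha.\alpha$. Let $\SH\subset H^*(X,\bC)$ be the subalgebra generated by $H^2(X,\bC)$. The intersection pairing is nondegenerate on $\SH$, and $\SH^6=\Sym^3H^2(X,\bC)$. As a representation of the Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}_{26}$, we have by \cite{GKLR}
\begin{equation}\label{eq:llv}
H^*(X,\bC)=V_{(5)}\oplus V_{(2,2)},\qquad V_{(5)}=\SH.
\end{equation}

\begin{lemma}\label{lem:number}
Let $r,u\in\Lambda^\vee$ with $q(r)=-4$ and $q(u)=-8/3$. Let $P\in H^{10}(X,\bC)$ satisfy $\alpha P=0$ for all $\alpha\in r^\perp$. Let $E\in H^6(X,\bC)$ satisfy $\alpha^5E=0$ for all $\alpha\in u^\perp$. Then there are constants $A,B$ with
\begin{equation}\label{eq:volumes}
\int_XP\alpha^5=A\,(r.\alpha)^5,\qquad\int_XE\alpha^7=B\,(u.\alpha)^3q(\alpha)^2
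\end{equation}
for all $\alpha\in H^2(X,\bC)$. If $AB\neq0$ and $|r.u|\geq2$, then $PE\neq0$.
\end{lemma}

\begin{proof}
The first formula is clear. Let $e\in\SH^6$ be the orthogonal projection of $E$. By the Fujiki relation, $\int E\alpha^7=\int e\alpha^7$ is a fixed nonzero multiple of the third derivative $\partial_e(q^5)$. It is thus divisible by $q(\alpha)^2$. It is divisible by $(u.\alpha)^3$ by assumption. This gives the second formula.

Let $q^\vee\in\Sym^2H^2(X,\bC)$ be the dual form. Since $b_2(X)=24$, we have $\partial_{q^\vee}(q^5)=320q^4$, and
\[\partial_u^3(q^5)=480(u.\alpha)^3q^2+240\,q(u)(u.\alpha)q^3,\qquad\partial_u\partial_{q^\vee}(q^5)=2560(u.\alpha)q^3.\]
If $B\neq0$, it follows that $e$ is a nonzero multiple of $u^3-\frac3{32}q(u)\,u\,q^\vee$.

Next we show that $P\in\SH$. Take $\alpha\in r^\perp$ with $q(\alpha)\neq0$. The class $P$ has middle degree and is killed by multiplication by $\alpha$, so it is killed by the whole Lefschetz $\mathfrak{sl}_2$ of $\alpha$. These triples generate the stabiliser $\mathfrak{so}_{25}\subset\mathfrak{so}_{26}$ of $r$. By the branching rule, $V_{(2,2)}$ has no $\mathfrak{so}_{25}$-invariants. Thus $P\in\SH$ by \eqref{eq:llv}.

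Consequently $\int PE\alpha^2=\int Pe\alpha^2$. By the first formula in \eqref{eq:volumes}, this is a nonzero multiple of
\[(r.\alpha)^2\Big((r.u)^3-\tfrac3{32}\,q(u)q(r)\,(r.u)\Big)=(r.\alpha)^2\big((r.u)^3-(r.u)\big).\qedhere\]
\end{proof}

\subsection{Limit cycles}\label{subsec:limits}

\begin{proof}[Proof of Theorem \ref{thm:incidence}]
Let $h$ be the pullback of an ample class on $Y$, and let $c\in N_\bQ$ be a flopping wall class. Consider a very general small deformation $X_s$ of $X$ on which $h$ and $c$ remain of type $(1,1)$. It has Picard rank two. The class $h$ remains big and semiample, because its sections extend by Kawamata--Viehweg vanishing. It is not ample, since $h.c=0$. So it defines an extremal contraction of $X_s$, with ray generated by $\pm c$.

Let $Z_s\subset X_s$ be the subvariety of Proposition \ref{prop:extremal}(2) or (3), transported from one fixed example. Classes in $c^\perp$ are pulled back from the contraction, where the image of $Z_s$ has dimension $0$ or $4$. Hence $[Z_s]$ satisfies the hypothesis on $P$, respectively on $E$, in Lemma \ref{lem:number}. The constant in \eqref{eq:volumes} is nonzero, because $Z_s$ has positive volume. Up to sign it equals the constant of the fixed example, so the volumes of the $Z_s$ stay bounded as $s\to0$. By Bishop's theorem, they converge along a sequence to an effective cycle $Z_c$ on $X$, whose class has the same properties.

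The variety $Z_s$ is swept out by lines whose class is, up to sign, a fixed multiple of $c$. Taking limits again, each point of $Z_c$ lies on a connected effective $1$-cycle whose class is a nonzero multiple of $c$. Such a cycle has $h$-degree zero, so it lies in a fibre of $\pi$. If $c^2=-4$, then $Z_s\cong\bP^5$, and any two points of $Z_c$ lie on one such cycle.

Therefore $Z_r$ lies in a single fibre $\pi^{-1}(y)$, which has dimension five and satisfies (1). For $u$ as in (2), Lemma \ref{lem:number} gives $[Z_r][Z_u]\neq0$. So $Z_u$ meets $\pi^{-1}(y)$, and the $1$-cycle through a point of the intersection proves (2).
\end{proof}

\section{Singularities in the standard families}\label{sec:standard}

We now collect the properties which distinguish our examples from the standard ones. Quiver varieties are treated in Section \ref{subsec:quiver} through their class groups. The other families are treated in Section \ref{subsec:codim2} through their du Val strata.

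\subsection{Quiver varieties}\label{subsec:quiver}
We allow arbitrary quivers, possibly with loops, and arbitrary dimension vectors and parameters. Framed quiver varieties are included by adding a vertex of dimension one. Write $\fM_\theta(v)$ for the quiver variety with dimension vector $v$, stability parameter $\theta$ and deformation parameter zero. Let $\langle\,,\rangle$ be the negative of the Cartan form, so that $\langle e,e\rangle\geq-2$ for each vertex $e$. Let $\Sigma$ be the set of dimension vectors of simple modules over the preprojective algebra. We use the following results of Crawley-Boevey \cite{CB01,CB02} and of Bellamy and Schedler \cite{BS21}.
\begin{enumerate}
\item[(Q1)] Every germ of a quiver variety is the germ at the vertex of a product of symmetric powers $\Sym^n\fM_0(\sigma)$ with $\sigma\in\Sigma$. A factor of positive dimension with $n>1$ occurs only if $\fM_0(\sigma)$ is a surface.
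\item[(Q2)] For $\sigma\in\Sigma$, the variety $\fM_\theta(\sigma)$ is normal of dimension $\langle\sigma,\sigma\rangle+2$, and birational over $\fM_0(\sigma)$. Its smooth locus is the stable locus.
\item[(Q3)] If the product in (Q1) has a projective symplectic resolution, then each $\sigma$ is indivisible or of O'Grady type. The latter means $\sigma=2\tau$ with $\langle\tau,\tau\rangle=2$.
\item[(Q4)] For every nonzero dimension vector $v$, we have $\dim\fM_0(v)\geq\langle v,v\rangle+2$.
\end{enumerate}
For (Q4), compare the dimension of the zero fibre of the moment map, computed in \cite[Theorem 4.4]{CB01}, with its expected dimension. This gives a decomposition of $v$ into positive roots $\beta_j$ with $\sum(\langle\beta_j,\beta_j\rangle+2)\geq\langle v,v\rangle+2$. It can be refined to a decomposition into elements of $\Sigma$ without decreasing the sum.

Factors with $n>1$ and factors of O'Grady type have a du Val stratum of type $A_1$.

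When $\sigma$ has an entry equal to $1$, the next lemma is due to McGerty and Nevins \cite{MN} and to Bellamy, Craw and Schedler \cite{BCS}. We deduce the general case from \cite{MN}, and then follow the argument of \cite{BCS}.

\begin{lemma}\label{lem:vgit}
Let $\sigma\in\Sigma$ be indivisible and supported on $k$ vertices.
\begin{enumerate}
\item For generic $\theta$, the group $H^2(\fM_\theta(\sigma),\bQ)$ is spanned by the line bundles attached to stability parameters. In particular, its dimension is at most $k-1$.
\item Every projective crepant resolution of $\fM_0(\sigma)$ is of the form $\fM_\theta(\sigma)$. So is every normal projective contraction of such a resolution over $\fM_0(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal V_j$ be the tautological bundles on $\fM=\fM_\theta(\sigma)$, and fix a vertex $i$ in the support. Let $\fM^f$ be the smooth Nakajima variety with dimension vector $\sigma$, a framing of dimension one at $i$, and stability a small generic perturbation of $\theta$. For one sign of the perturbation, the locus where the framing covector vanishes is the projective bundle $p\colon\bP(\mathcal V_i)\to\fM$. The covector annihilates the framing vector, so the normal bundle of the inclusion $\kappa\colon\bP(\mathcal V_i)\hookrightarrow\fM^f$ is the relative cotangent bundle of $p$. Hence
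\[p_*\kappa^*\kappa_*p^*\gamma=\pm\sigma_i\,\gamma\qquad\text{for all }\gamma\in H^*(\fM,\bQ).\]
By \cite{MN}, the class $\kappa_*p^*\gamma$ is a polynomial in the Chern classes of the tautological bundles of $\fM^f$. These bundles restrict to $p^*\mathcal V_j\otimes\calO(1)$. So $\gamma$ is a polynomial in the Chern classes of the $\mathcal V_j$, which proves (1).

Suppose that $\theta_0$ lies on the boundary of the GIT chamber of $\theta$. Then $\fM_{\theta_0}(\sigma)$ is singular by (Q2), so $\fM_\theta(\sigma)\to\fM_{\theta_0}(\sigma)$ contracts a curve. Together with (1), this shows that the chamber maps onto the relative ample cone. Hence each face of the nef cone defines some $\fM_{\theta_0}(\sigma)$. If a facet defines a small contraction, the adjacent chamber gives its flop. Any two projective crepant resolutions are connected by flops, so (2) follows.
\end{proof}

\begin{proposition}\label{prop:rank}
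Let $(Y,y)$ be a germ of a quiver variety of dimension ten which has a projective crepant resolution. If $\dim\Sing Y\leq4$, then the class group $\Cl(Y,y)$ has rank at most three.
\end{proposition}

\begin{proof}
Each singular factor in (Q1) is singular only in codimension at least six, so it has dimension at least six. Thus there is at most one such factor, and we may assume that there is one. It has no du Val stratum. By Theorem \ref{thm:cone}(2) and (Q3), it is $\fM_0(\sigma)$ with $\sigma\in\Sigma$ indivisible. Put $d=\langle\sigma,\sigma\rangle+2\leq10$.

Let $e$ be a vertex in the support of $\sigma$. Adding a simple module of dimension vector $e$ maps $\fM_0(\sigma-e)$ injectively into the singular locus, by (Q2). By (Q4) we obtain
\[d-6\geq\langle\sigma-e,\sigma-e\rangle+2\geq d-2\langle\sigma,e\rangle-2,\]
that is, $\langle\sigma,e\rangle\geq2$. Therefore
\[2\sum_e\sigma_e\leq\sum_e\sigma_e\langle\sigma,e\rangle=d-2\leq8,\]
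and $\sigma$ is supported on at most four vertices.

The resolution $\fM_\theta(\sigma)\times\bC^{10-d}$ is small and retracts onto its central fibre. Since the singularities are rational, $\Cl(Y,y)$ embeds into its second cohomology group. We conclude by Lemma \ref{lem:vgit}(1).
\end{proof}

\subsection{Du Val strata}\label{subsec:codim2}
By a \textbf{Coulomb branch} we mean the variety $\mathcal M(G,\mathbf N)$ which Braverman, Finkelberg and Nakajima \cite{BFN} attach to a representation $\mathbf N$ of a connected reductive group $G$. Tori give the hypertoric varieties.

\begin{lemma}\label{lem:coulomb}
The du Val strata of Coulomb branches and of slices in affine Grassmannians have type $A$ or $D$.
\end{lemma}

\begin{proof}
In affine Grassmannians only type $A$ occurs, by \cite{MOV}. A Coulomb branch of dimension $2n$ has a flat map $\varpi$ to $\mathfrak t/W\cong\bC^n$ whose components Poisson commute \cite{BFN}. Let $S$ be a du Val stratum. By flatness, $\varpi(S)$ has codimension at most two.

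Suppose that the codimension is two. Near a general point, $S$ is then the common zero set of two commuting functions $f,g$. Pass to the smooth local cover $\bC^2\times S$ of $(\bC^2/\Gamma)\times S$. The symplectic form lifts to a symplectic form $\omega$, and $\{0\}\times S$ is a symplectic submanifold, being the fixed locus of $\Gamma$. Since $df\wedge dg\wedge\omega^{n-1}=0$, the form $\omega^{n-1}$ vanishes on the general fibres of $(f,g)$. These fibres converge, as currents, to a positive multiple of $\{0\}\times S$. So $\omega^{n-1}$ vanishes there as well, which is a contradiction.

Hence a general point of $S$ lies over some $\xi\in\mathfrak t$ contained in at most one hyperplane defined by a root of $G$ or a weight of $\mathbf N$. It is contained in exactly one, because the Coulomb branch is smooth away from these hyperplanes. By localisation \cite[\S5]{BFN}, we may replace $(G,\mathbf N)$ by $(Z_G(\xi),\mathbf N^\xi)$. The subtorus $T'$ of corank one defined by the hyperplane is now central and acts trivially on $\mathbf N$. By \cite[\S3(vii)]{BFN}, $\mathcal M(G,\mathbf N)$ is the quotient of $T^*(\bC^*)^{n-1}\times\mathcal M(G/T',\mathbf N)$ by a finite group which acts freely, by translations, on the first factor. Finally, Coulomb branches of groups of rank one have singularities of type $A$ or $D$ \cite[Theorem 4.1 and Lemma 6.9]{BFN}.
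\end{proof}

\begin{lemma}\label{lem:quotient}
Let $\Gamma\subset\mathrm{Sp}_{10}(\bC)$ be finite. Suppose that the germ of $\bC^{10}/\Gamma$ at the origin is not a product, has a projective crepant resolution, and has a du Val stratum of type $E_6$. Then it also has one of type $A_1$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:cone}(2) and \cite{Ver}, the group $\Gamma$ is generated by symplectic reflections. It is symplectically irreducible, since the quotient is not a product. It does not preserve a Lagrangian subspace, since then all du Val strata would have type $A$. In Cohen's classification \cite{Coh}, the only remaining primitive group in this dimension has all its reflections of order two. So $\Gamma$ is imprimitive. The fixed space of a reflection which exchanges two of the five blocks gives a stratum of type $A_1$.
\end{proof}

\begin{lemma}\label{lem:nilpotent}
Let $\widetilde O$ be a finite connected cover of a nilpotent orbit $O$ in a simple Lie algebra $\mathfrak g$. Then $\operatorname{Spec}\bC[\widetilde O]$ does not have du Val strata of all three types $E_6$, $A_5$ and $D_4$.
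\end{lemma}

\begin{proof}
If $\mathfrak g$ is classical, the du Val strata of the normalisation of $\overline O$ have type $A$ or $D$ \cite{KP}. The same holds for covers, since subgroups of cyclic or binary dihedral groups are cyclic or binary dihedral.

Let $\mathfrak g$ be exceptional. The Picard rank of a $\bQ$-factorial terminalisation of $\operatorname{Spec}\bC[\widetilde O]$ is the dimension of the centre of a Levi subalgebra \cite[\S7.2]{LMM}, so it is at most eight. The exceptional divisors over a du Val stratum correspond to the monodromy orbits on its Dynkin diagram. Strata of types $E_6$, $A_5$ and $D_4$ would therefore give at least $4+3+2=9$ exceptional divisors. Their classes are linearly independent, which is a contradiction.
\end{proof}

\section{From a birational involution to new singularities}\label{sec:construction}

We can now construct the examples. More precisely, we prove the following.

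\begin{theorem}\label{thm:main}
Let $R_1=E_6$ and $R_2,R_3\in\{E_6,A_5,D_4\}$. There is a contraction $\pi\colon X\to Y$ such that $Y$ has exactly three du Val strata, of types $R_1,R_2,R_3$, and there is a point $y$ on all three with the following properties.
\begin{enumerate}
\item The germ $(Y,y)$ is the germ at the vertex of a conical symplectic variety which has a projective symplectic resolution.
\item It is not a product.
\item It is not a germ of a quiver variety.
\item It is not a germ of a finite quotient of a symplectic vector space, of a Coulomb branch, or of a slice in an affine Grassmannian.
\item If $(R_2,R_3)=(A_5,D_4)$, then $(Y,y)\times(\bC^k,0)$ is not a germ of $\operatorname{Spec}\bC[\widetilde O]$, for any $k\geq0$ and any finite cover $\widetilde O$ of a nilpotent orbit of a simple Lie algebra.
\end{enumerate}
\end{theorem}

We set up the lattices in Section \ref{subsec:lattices}. In Section \ref{subsec:involution} we find a singular point on the regular model of an involution. In Section \ref{subsec:proof} we show that its image under a further contraction has the required properties.

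\subsection{The lattices}\label{subsec:lattices}
Write $[x]$ for the class of $x\in E_6^\vee$ in $E_6^\vee/E_6\cong\bZ/3\bZ$. We define
\[M:=\{(x_1,x_2,x_3)\in(E_6^\vee)^3\mid[x_1]=[x_2]=[x_3]\}.\]
This is the orthogonal complement of one copy of $E_6$ in the Niemeier lattice with root system $E_6^4$. It is even, and
\[M^\vee=\{(x_1,x_2,x_3)\in(E_6^\vee)^3\mid[x_1]+[x_2]+[x_3]=0\}.\]
Its discriminant form is that of $A_2$. An even lattice of signature $(3,21)$ with this discriminant form is unique up to isometry, so we may identify $\Lambda$ with $U^3\oplus M$.

A vector of $M^\vee\setminus E_6^3$ has at least two entries outside $E_6$, so its square is at most $-8/3$. Hence the only divisorial wall classes in $M_\bQ$ are the roots of $E_6^3$.

We call the $27$ vectors $b\in E_6^\vee$ with $b^2=-4/3$ and $[b]=1$ the \textbf{weights}. They generate $E_6^\vee$, and they correspond to the lines on a cubic surface. Two distinct weights have product $2/3$ or $-1/3$. A weight and a root have product $0$ or $\pm1$. Each weight lies in five triples of weights with sum zero, and the roots orthogonal to such a triple form a system $D_4$.

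Fix two distinct triples $\{b_1,b_2,b_3\}$ and $\{b_3,b_4,b_5\}$. Let $\Pi\subset E_6\otimes\bQ$ be the plane spanned by the first. It contains no root: the products of such a root with $b_1,b_2,b_3$ would force it to equal some $(b_i-b_j)/2$, which has square $-1$. Choose a root $\rho$ orthogonal to $\Pi$, and put
\[V(E_6):=E_6\otimes\bQ,\qquad V(A_5):=\rho^\perp,\qquad V(D_4):=(b_4-b_5)^\perp.\]

\begin{lemma}\label{lem:spaces}
Let $R\in\{E_6,A_5,D_4\}$. The space $V(R)$ contains $\Pi$, and is spanned by $\Pi$ and the roots it contains. These roots form a system of type $R$, which is not orthogonal to $b_1$.
\end{lemma}

\begin{proof}
This is clear for $E_6$. It is also clear for $A_5$, since the roots orthogonal to $\rho$ form a system $A_5$ which spans $\rho^\perp$.

For $i=1,2$ we have $b_i.(b_4+b_5)=-2/3$, so $b_i.b_4=b_i.b_5=-1/3$. Thus $\Pi\subset V(D_4)$. A root $\beta\in V(D_4)$ satisfies $\beta.b_3=-2\beta.b_4$, so it is orthogonal to the second triple. Hence the roots of $V(D_4)$ form a system $D_4$, whose orthogonal complement in $V(D_4)$ is $\bQ b_3$. This line does not contain $b_1$.
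\end{proof}

\subsection{The involution}\label{subsec:involution}
Let $N_0:=M\cap\Pi^3$. This lattice has rank six, and $(N_0)_\bQ$ contains no divisorial wall class. It contains
\[r:=(b_1,b_1,b_1),\qquad r^2=-4.\]
Let $\mathcal U\subset M^\vee$ consist of $(b_1,-b_2,0)$, $(b_1,-b_3,0)$ and all vectors obtained from these by permuting the entries. Each $u\in\mathcal U$ is a wall class with
\begin{equation}\label{eq:ru}
u^2=-8/3,\qquad r.u=-2.
\end{equation}
The set $\mathcal U$ spans $\Pi^3$. Indeed, its span contains $(0,b_2-b_3,0)$ and $(2b_1,b_1,0)$ together with their permutations.

\begin{proposition}\label{prop:involution}
Let $\pi_0\colon X\to Y_0$ be a small contraction whose lattice contains $N_0$. There is a point $y_0\in Y_0$ such that:
\begin{enumerate}
\item the fibre over $y_0$ supports a $1$-cycle whose class is a nonzero multiple of $r$;
\item the germ $(Y_0,y_0)$ is neither a product nor a germ of a quiver variety.
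\end{enumerate}
\end{proposition}

\begin{proof}
Let $y_0$ be the point which Theorem \ref{thm:incidence} attaches to $r$. It satisfies (1). By \eqref{eq:ru}, the curves over $y_0$ span a space containing $\mathcal U$, hence containing $(N_0)_\bQ$. No nonzero class in $N_0$ is therefore trivial on the fibre. Since $\pi_0$ is small, $\Cl(Y_0,y_0)$ has rank at least six. On the other hand, $\dim\Sing Y_0\leq4$ by Corollary \ref{cor:small}. By Proposition \ref{prop:rank}, $(Y_0,y_0)$ is not a germ of a quiver variety.

Suppose that it is a product. A singular factor has dimension at least six, so one of the two factors is smooth. Then $y_0$ lies on a leaf of positive dimension, and its fibre has dimension at most four. This contradicts Theorem \ref{thm:incidence}.
\end{proof}

\begin{remark}
The lattice $N_0$ is the coinvariant lattice of a symplectic birational involution. To see this, let $\mathrm{pr}$ be the orthogonal projection onto $\Pi$. It sends each weight to some $b_i$ or $-b_i/2$. So $2\,\mathrm{pr}$ preserves $E_6^\vee$ and acts by $-1$ on $E_6^\vee/E_6$. It follows that $\mathrm{id}-2\,\mathrm{pr}$, applied to all three entries, is an involution of $M$. We extend it by the identity on $U^3$. Its coinvariant lattice $N_0$ is negative definite and spans no divisorial wall class. It is therefore the unique class of rank six in \cite[Table 1]{MM}. Proposition \ref{prop:involution} thus applies to the regular models constructed in \cite[Theorem 1.3]{Mq} whenever the group contains this involution.
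\end{remark}

\subsection{Proof of the main theorem}\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put
\[N:=M\cap\big(V(R_1)\oplus V(R_2)\oplus V(R_3)\big).\]
By Lemma \ref{lem:spaces}, $N$ contains $N_0$ and is rationally spanned by wall classes. The divisorial wall classes in $N_\bQ$ form the root system $R_1\oplus R_2\oplus R_3$, and $r$ is orthogonal to none of its components.

Choose $h\in U^3$ of positive square, and a very general period orthogonal to $h$ and $N$. Choose a general $\theta\in N_\bQ$ orthogonal to $N_0$. The wall classes of $N_\bQ$ orthogonal to $\theta$ are then exactly those of $(N_0)_\bQ$. Let $X$ be a marked manifold with this period, such that the closure of its K\"ahler cone contains $h+\varepsilon\theta$ for all small $\varepsilon\geq0$. It is projective, since $h^2>0$. The classes $h+\varepsilon\theta$ and $h$ define morphisms
\[X\xrightarrow{\ \pi_0\ }Y_0\longrightarrow Y.\]
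Here $\pi_0$ is a small contraction with lattice $N_0$, and the composition $\pi$ has lattice $N$. Let $y_0\in Y_0$ be the point of Proposition \ref{prop:involution}, and let $y$ be its image.

By Lemma \ref{lem:duval}, $Y$ has exactly three du Val strata, of types $R_1,R_2,R_3$. All three contain $y$, because $\pi^{-1}(y)$ supports a nonzero multiple of $r$. Note that none of them has type $A_1$.

Claim (1) follows from Theorem \ref{thm:cone}. If $(Y,y)$ were a product, then $(Y_0,y_0)$ would be one by Lemma \ref{lem:product}. This contradicts Proposition \ref{prop:involution}, and proves (2).

Suppose that $(Y,y)$ is a germ of a quiver variety. By (2), only one factor in (Q1) has positive dimension. As there is no stratum of type $A_1$, (Q3) shows that this factor is $\fM_0(\sigma)$ with $\sigma\in\Sigma$ indivisible. By Theorem \ref{thm:cone}(2), the germs of $X$ and $Y_0$ over $y$ extend to a projective crepant resolution of $\fM_0(\sigma)$ and a contraction of it. By Lemma \ref{lem:vgit}(2), the latter is a quiver variety. Then $(Y_0,y_0)$ is a germ of a quiver variety, which contradicts Proposition \ref{prop:involution}. This proves (3).

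Finally, $(Y,y)$ is not a product, has a du Val stratum of type $E_6$, and has none of type $A_1$. So (4) follows from Lemmas \ref{lem:coulomb} and \ref{lem:quotient}. Claim (5) follows from Lemma \ref{lem:nilpotent}.
\end{proof}

\end{document}
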